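\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumerate}
\usepackage[T1]{fontenc}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\supp}{\operatorname{supp}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[A Second Order Shannon Theorem]{A Second Order Shannon Theorem for Acylindrically Hyperbolic Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a random walk $X_n$ on a countable group whose step distribution $\mu$ has finite entropy, the Shannon theorem says that $-\frac1n\log\mu^n(X_n)$ converges to the asymptotic entropy $h$. We determine the fluctuations in this theorem for every non-degenerate walk of finite entropy on an acylindrically hyperbolic group, with no symmetry assumption and no moment condition in any metric. They are Gaussian of order $\sqrt n$ if and only if $\sum_g\mu(g)\log^2\mu(g)<\infty$, and otherwise they have the same limit laws as a sum of independent copies of $-\log\mu(X_1)$. We also show that $H(\mu^n)-nh$ always has order $\log n$, and that it equals $\frac12\log n+O(1)$ when the above sum is finite.
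\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a countable group and let $\mu$ be a probability measure on $G$. We call $\mu$ \emph{non-degenerate} if its support generates $G$ as a semigroup. Let $g_1,g_2,\dots$ be independent with law $\mu$, so that $X_n\coloneqq g_1\cdots g_n$ has law $\mu^n$, the $n$th convolution power. The \emph{information} of the walk at time $n$ and its \emph{entropy} are
\[
I_n\coloneqq-\log\mu^n(X_n),\qquad H_n\coloneqq\E I_n=H(\mu^n).
\]
If $H(\mu)<\infty$, then $H_n/n$ converges to the \emph{asymptotic entropy} $h$ of Avez \cite{avez}. The Shannon theorem of Derriennic \cite{derriennic} and Kaimanovich and Vershik \cite{KV} asserts that $I_n/n\to h$ almost surely. This is a law of large numbers, and it leaves two questions open: how large is $H_n-nh$, and what is the limit law of $I_n-nh$?

We answer both questions when $G$ is acylindrically hyperbolic. This class includes the non-elementary hyperbolic and relatively hyperbolic groups, the mapping class groups of closed surfaces of positive genus, and $\mathrm{Out}(F_k)$ for $k\ge2$ \cite{osin}. Our only hypotheses on $\mu$ are non-degeneracy and finite entropy.

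The first question belongs to boundary theory, since $H_n-nh$ is the conditional entropy of $X_n$ given the Poisson boundary. For hyperbolic groups, Kaimanovich \cite{kaimanovich} showed that the conditional entropy given the Gromov boundary is $o(n)$ when $\mu$ has finite entropy and finite logarithmic moment. Chawla, Forghani, Frisch and Tiozzo \cite{CFFT} removed the moment condition and treated all acylindrically hyperbolic groups. Their estimate is again $o(n)$. We know of no earlier rate that holds for all measures of finite entropy, even on a free group.

The second question arises in the study of cutoff, where concentration of the information is a basic tool \cite{BL,HHPS}. It has mostly been approached through the Green distance, whose rate of escape is $h$ \cite{BHM}. A central limit theorem for the Green distance was proved by Bj\"orklund \cite{bjorklund} for symmetric, finitely supported measures on hyperbolic groups. The deviation inequalities of Mathieu and Sisto \cite{MS} extend this to acylindrically hyperbolic groups, for symmetric measures under tail conditions that are at least exponential in a word metric. Gilch \cite{gilch} proved a central limit theorem for the entropy of random walks on free products.

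To state our results, put
\[
\iota_i\coloneqq-\log\mu(g_i),\qquad \Sigma_n\coloneqq\sum_{i=1}^n\bigl(\iota_i-H(\mu)\bigr),\qquad V(\mu)\coloneqq\E\iota_1^2=\sum_{g\in G}\mu(g)\log^2\mu(g).
\]

\begin{theorem}\label{thm:entropy}
Let $G$ be a countable acylindrically hyperbolic group and $\mu$ a non-degenerate probability measure on $G$ with finite entropy. There is $C>0$ such that, for all $n\ge1$,
\[
\tfrac12\log n-C\le H_n-nh\le\log n+C.
\]
If $V(\mu)<\infty$, then $H_n=nh+\frac12\log n+O(1)$.
\end{theorem}

\begin{theorem}\label{thm:clt}
Let $G$ and $\mu$ be as in Theorem \ref{thm:entropy}. The following are equivalent.
\begin{enumerate}[(a)]
\item $V(\mu)<\infty$.
\item $(I_n-nh)/\sqrt n$ converges in distribution to a centered normal law of variance $\sigma^2>0$.
\item For some constants $a_n$, the sequence $(I_n-a_n)/\sqrt n$ has a tight subsequence.
\end{enumerate}
When these conditions hold, $\Var(I_n)/n\to\sigma^2$.
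\end{theorem}

\begin{theorem}\label{thm:stable}
Let $G$ and $\mu$ be as in Theorem \ref{thm:entropy}. There is $C>0$ such that, for all $n\ge1$,
\begin{equation}\label{eq:comparison}
\E\,(I_n-nh-\Sigma_n)^2\le Cn.
\end{equation}
If $V(\mu)=\infty$, then for any constants $a_n\in\mathbb{R}$ and $b_n>0$, the sequence $(I_n-nh-a_n)/b_n$ converges in distribution if and only if $(\Sigma_n-a_n)/b_n$ does, and the limits agree.
\end{theorem}

Together, Theorems \ref{thm:clt} and \ref{thm:stable} show that $I_n$ has a non-degenerate limit law after centering and scaling exactly when $\iota_1$ lies in the domain of attraction of a stable law. The lengths of the steps play no role. Note that \eqref{eq:comparison} holds even when $I_n$ and $\Sigma_n$ are not square integrable.

The following example shows that the upper bound in Theorem \ref{thm:entropy} has the best possible coefficient. Let $\lambda$ be the step distribution of simple random walk on $F_2$, let $1<\alpha<2$, and let $\mu=\sum_{j\ge1}r_j\lambda^j$, where $r_j$ is proportional to $j^{-1-\alpha}$. Since $(r_j)$ has finite mean, $\mu$ has finite entropy. By the local limit theorem for stable laws \cite[\S50]{GK}, the largest atom of the $n$th convolution power of $(r_j)$ has mass $O(n^{-1/\alpha})$. Lemma \ref{lem:lower} below then gives
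\[
H_n-nh\ge\alpha^{-1}\log n-C.
\]
In particular, the hypothesis $V(\mu)<\infty$ cannot be dropped from the last assertion of the theorem.

As an application, we settle the corresponding question for the Green distance. Let $\cG(g)\coloneqq\sum_{k\ge0}\mu^k(g)$. The probability that the walk ever visits $g$ is $\cG(g)/\cG(e)$, and the \emph{Green distance} from $e$ to $g$ is $d_\mu(g)\coloneqq\log\cG(e)-\log\cG(g)$.

\begin{theorem}\label{thm:green}
Let $G$ and $\mu$ be as in Theorem \ref{thm:entropy}. Then $(d_\mu(X_n)-nh)/\sqrt n$ converges in distribution if and only if $V(\mu)<\infty$, and in that case the limit is the normal law of Theorem \ref{thm:clt}.
\end{theorem}

\begin{proof}
By Theorem \ref{thm:clt}, it is enough to show that the nonnegative variable $I_n+\log\cG(X_n)$ has mean $O(\log 2n)$. For an integer $j\ge1$, the set $E_j$ of those $g$ with $j-1\le-\log\mu^n(g)<j$ has at most $e^j$ elements. The bound \eqref{eq:decay} below gives
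\[
\sum_{g\in E_j}\cG(g)\le\sum_{k\ge0}\min\{1,Ce^j\theta^k\}\le C'j.
\]
Consequently $\E\bigl[\cG(X_n)e^{I_n}(1+I_n)^{-3}\bigr]\le C'\sum_j j^{-2}$. Two applications of Jensen's inequality yield $\E[I_n+\log\cG(X_n)]\le3\log(1+H_n)+O(1)$, as required.
\end{proof}

\section{Preliminaries}\label{sec:prelim}

From now on $G$ and $\mu$ are as in Theorem \ref{thm:entropy}. The letter $C$ denotes a positive constant which does not depend on any time parameter and may change from line to line. We write $\|\cdot\|_2$ for the norm of $L^2(\P)$.

We first recall the geometric notions. In a geodesic metric space $(\cX,d)$, the \emph{Gromov product} is $(x|y)_w\coloneqq\frac12(d(w,x)+d(w,y)-d(x,y))$. It is $1$-Lipschitz in $w$ and satisfies
\begin{equation}\label{eq:identity}
(x|y)_w+(w|y)_x=d(w,x).
\end{equation}
For $\delta>0$, the space is \emph{$\delta$-hyperbolic} if all $w,x,y,z\in\cX$ satisfy
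\begin{equation}\label{eq:hyp}
(x|z)_w\ge\min\{(x|y)_w,(y|z)_w\}-\delta,
\end{equation}
or equivalently, if all $w,x,y,z\in\cX$ satisfy
\begin{equation}\label{eq:four}
d(w,x)+d(y,z)\le\max\{d(w,y)+d(x,z),\,d(w,z)+d(x,y)\}+2\delta.
\end{equation}
An isometric action of $G$ on $\cX$ is \emph{acylindrical} if for every $\epsilon>0$ there are $R,N_0>0$ such that, whenever $d(x,y)\ge R$, at most $N_0$ elements of $G$ move both $x$ and $y$ by at most $\epsilon$. The group is \emph{acylindrically hyperbolic} if it has a non-elementary acylindrical action on a hyperbolic space. We fix such an action and a point $o\in\cX$, and we abbreviate
\[
|g|\coloneqq d(o,go),\qquad(g|g')\coloneqq(go|g'o)_o.
\]

By \cite[Theorem 1.1]{osin}, $G$ contains infinitely many loxodromic elements whose pairs of fixed points in $\partial\cX$ are disjoint. In particular, it has a non-abelian free subgroup and is not amenable. Convolution by $\mu$ on $\ell^2(G)$ therefore has spectral radius less than one \cite{DG}, and so there is $\theta\in(0,1)$ with
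\begin{equation}\label{eq:decay}
\mu^k(g)\le C\theta^k\quad\text{for all }k\ge0\text{ and }g\in G.
\end{equation}
It follows that $h\ge-\log\theta>0$.

Next we recall some facts about entropy. For discrete random variables $Z$ and $Z'$, let $\cI(Z|Z')$ be the function $-\log\P(Z=x\mid Z'=z)$ evaluated at $(x,z)=(Z,Z')$. Its mean is the conditional entropy $H(Z|Z')$. When $Z'$ is constant we write $\cI(Z)$ and $H(Z)$, so that $I_n=\cI(X_n)$. Bayes' rule gives $\cI(Z)-\cI(Z')=\cI(Z|Z')-\cI(Z'|Z)$, and hence
\begin{equation}\label{eq:rokhlin}
\E|\cI(Z)-\cI(Z')|\le H(Z|Z')+H(Z'|Z).
\end{equation}
Our upper bounds on information all come from the following standard coding inequality.

\begin{lemma}\label{lem:coding}
Let $Q(x|z)\ge0$ satisfy $\sum_xQ(x|z)\le1$ for every $z$, and suppose that $Q(Z|Z')>0$ almost surely. Then
\[
\cI(Z|Z')=-\log Q(Z|Z')+W,\quad\text{where }\E W\le0\text{ and }\E\max\{W,0\}^2\le2.
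\]
\end{lemma}

\begin{proof}
We have $\E e^W\le\sum_z\P(Z'=z)\sum_xQ(x|z)\le1$. Jensen's inequality gives $\E W\le0$, and Markov's inequality gives $\P(W>t)\le e^{-t}$.
\end{proof}

For $0\le n\le N$, put $X_{n,N}\coloneqq g_{n+1}\cdots g_N$ and $I_{n,N}\coloneqq-\log\mu^{N-n}(X_{n,N})$. The failure of the information to be additive is measured by
\begin{equation}\label{eq:defect}
D_{n,N}\coloneqq I_n+I_{n,N}-I_N=\cI(X_n|X_N)\ge0.
\end{equation}
In particular $I_n\le\iota_1+\dots+\iota_n$ and $H_n\le nH(\mu)$. Finally, for every random walk of finite entropy on a countable group, the increments $H_{n+1}-H_n$ are non-increasing and converge to $h$ \cite[\S1]{KV}. Thus $H_n-nh$ is nonnegative and nondecreasing, and
\begin{equation}\label{eq:limit}
H_n-nh=\lim_{N\to\infty}H(X_n|X_N).
\end{equation}

\section{Proofs of the main theorems}

The upper bound in Theorem \ref{thm:entropy} and the limit theorems rest on one estimate, which says that the endpoint of the walk nearly determines each intermediate position. It is proved in Section \ref{sec:deviation}.

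\begin{theorem}\label{thm:deviation}
There is $C>0$ such that, for all $1\le n\le N$,
\begin{align}
\|D_{n,N}\|_2&\le C\log2N,\label{eq:L2}\\
\E D_{n,N}&\le\log\bigl(\E|I_n-H_n|+\log2N\bigr)+C.\label{eq:L1}
\end{align}
\end{theorem}

We stress that \eqref{eq:L2} is a bound on a second moment, although $\iota_1$ is only assumed to be integrable. To exploit it we use the next lemma. For bounded rather than logarithmic errors it is due to Mathieu and Sisto \cite[Section 4]{MS}, and we follow their method.

\begin{lemma}\label{lem:clt}
Let $F_n=f_n(g_1,\dots,g_n)$ be square integrable, and put $F_{n,N}\coloneqq f_{N-n}(g_{n+1},\dots,g_N)$. Suppose that $\|F_N-F_n-F_{n,N}\|_2\le C\log2N$ for $1\le n<N$. Then $\Var(F_n)/n$ has a finite limit $\sigma^2\ge0$, and $(F_n-\E F_n)/\sqrt n$ converges in distribution to the centered normal law of variance $\sigma^2$.
\end{lemma}

\begin{proof}
Centering does not increase $L^2$ norms, so we may assume that $\E F_n=0$. Fix $u,k\ge1$, and view $(0,ku]$ as a union of $k$ blocks of length $u$. Split it into two intervals made of $\lfloor k/2\rfloor$ and $\lceil k/2\rceil$ blocks, and continue in the same way until only single blocks remain. Each split produces one centered error term. Splits occur at depth $t\ge0$ only if $2^t<k$. At that depth there are at most $2^t$ of them, and they concern disjoint intervals of length at most $2ku/2^t$, so their error terms are independent. Therefore
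\[
\Bigl\|F_{ku}-\sum_{j=0}^{k-1}F_{ju,(j+1)u}\Bigr\|_2\le C\sum_{t\,:\,2^t<k}2^{t/2}\log\frac{4ku}{2^t}\le C\sqrt k\,\log2u.
\]
Now take $k=\lfloor n/u\rfloor$. For fixed $u$ we have $\|F_n-F_{ku}\|_2=O(\log n)$, whence
\[
\limsup_{n\to\infty}\frac1{\sqrt n}\Bigl\|F_n-\sum_{j=0}^{k-1}F_{ju,(j+1)u}\Bigr\|_2\le\epsilon_u\coloneqq\frac{C\log2u}{\sqrt u}.
\]
The summands are independent and identically distributed. Thus $\sigma_n\coloneqq\|F_n\|_2/\sqrt n$ satisfies $\limsup_n|\sigma_n-\sigma_u|\le\epsilon_u$. Since $\epsilon_u\to0$, the sequence $\sigma_n$ has a finite limit $\sigma$. The classical central limit theorem gives, for each real $\xi$,
\[
\limsup_{n\to\infty}\bigl|\E e^{i\xi F_n/\sqrt n}-e^{-\sigma_u^2\xi^2/2}\bigr|\le|\xi|\epsilon_u,
\]
and we conclude by letting $u\to\infty$.
\end{proof}

If $V(\mu)<\infty$, then $I_n$ is square integrable, and by \eqref{eq:L2} the lemma applies to $F_n=I_n$.

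The lower bounds use the fact that the walk can stand still. By non-degeneracy there is $p\ge1$ with $\mu^p(e)>0$. Taking $\beta\coloneqq\mu^p(e)/2$, we can write
\begin{equation}\label{eq:lazy}
\mu^p=\beta\delta_e+(1-\beta)\lambda
\end{equation}
for a probability measure $\lambda$. By \eqref{eq:decay}, we have $\sum_j\lambda^j(e)=(1-\beta)\sum_k\mu^{pk}(e)<\infty$.

\subsection{Proof of Theorem \ref{thm:entropy}}

We state the lower bound in a form that also covers the example in the introduction.

\begin{lemma}\label{lem:lower}
Suppose that $\mu^p=\sum_{j\ge0}r_j\lambda^j$, where $p\ge1$, $(r_j)$ is a probability distribution with finite mean, and $\lambda$ is a probability measure on $G$ with $\sum_j\lambda^j(e)<\infty$. Let $T_k$ be the random walk on $\Z$ with step distribution $(r_j)$. Then, for all $k\ge1$,
\[
H_{pk}-pkh\ge-\log\max_j\P(T_k=j)-C.
\]
\end{lemma}

\begin{proof}
Let $Y=(Y_j)_{j\ge0}$ be a $\lambda$-random walk independent of $(T_k)$. The processes $(X_{pk})$ and $(Y_{T_k})$ have the same law. For $M>k$,
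\[
H(X_{pk}|X_{pM})\ge H(Y_{T_k}|Y,T_M)\ge H(Y_{T_k}|Y)-\bigl(H(T_M)-H(T_{M-k})\bigr).
\]
Indeed, the bracket is the mutual information of $T_k$ and $T_M$, and once $Y$ is given, $Y_{T_k}$ is a function of $T_k$. Since $T_1$ has finite mean, $H(T_M)=O(\log M)$. Thus $(T_k)$ has zero asymptotic entropy, and the bracket tends to zero as $M\to\infty$. By \eqref{eq:limit} and Jensen's inequality,
\[
H_{pk}-pkh\ge H(Y_{T_k}|Y)\ge-\log\P(Y_{T_k}=Y_{T_k'}),
\]
where $T_k'$ is a copy of $T_k$ independent of everything else. Finally,
\[
\P(Y_{T_k}=Y_{T'_k})=\sum_{j\ge0}\P(|T_k-T_k'|=j)\,\lambda^j(e)\le2\max_j\P(T_k=j)\sum_{j\ge0}\lambda^j(e).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:entropy}]
Apply Lemma \ref{lem:lower} to \eqref{eq:lazy}. Then $T_k$ is binomial, so its largest atom has mass $O(k^{-1/2})$. This proves the lower bound when $p$ divides $n$. It follows for all $n$ because $H_n-nh$ is nonnegative and nondecreasing.

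For the upper bounds, note that $\E D_{n,2n}=2H_n-H_{2n}$. Since $2^{-j}H_{2^jn}\to nh$, telescoping gives
\[
H_n-nh=\sum_{j\ge0}2^{-j-1}\,\E D_{2^jn,\,2^{j+1}n}.
\]
Hence a bound $\E D_{n,2n}\le c\log n+C$ for all $n$ implies that $H_n-nh\le c\log n+C$. We always have $\E|I_n-H_n|\le2nH(\mu)$, so \eqref{eq:L1} provides such a bound with $c=1$. If $V(\mu)<\infty$, then $\E|I_n-H_n|\le C\sqrt n$ by Lemma \ref{lem:clt}, and \eqref{eq:L1} provides it with $c=\frac12$.
\end{proof}

\subsection{Proof of Theorems \ref{thm:clt} and \ref{thm:stable}}

We need the classical converse of the central limit theorem, in a version for subsequences.

\begin{lemma}\label{lem:converse}
If $(\Sigma_n-a_n)/\sqrt n$ has a tight subsequence for some constants $a_n$, then $V(\mu)<\infty$.
\end{lemma}

\begin{proof}
Let $\varphi\ge0$ be the characteristic function of $\iota_1-\iota_2$. By tightness there is $\xi>0$ such that $\varphi(\xi/\sqrt n)^n\ge\frac12$ along the subsequence. For these $n$,
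\[
n\,\E\bigl[1-\cos\bigl(\xi(\iota_1-\iota_2)/\sqrt n\bigr)\bigr]\le-n\log\varphi(\xi/\sqrt n)\le\log2.
\]
Fatou's lemma shows that $\iota_1-\iota_2$ is square integrable, and therefore so is $\iota_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stable}]
Let $F_n\coloneqq\iota_1+\dots+\iota_n-I_n$. Then $F_1=0$ and $F_N-F_n-F_{n,N}=D_{n,N}$. In particular $F_n=\sum_{k=2}^nD_{k-1,k}$, which is square integrable by \eqref{eq:L2}. Lemma \ref{lem:clt} gives $\Var(F_n)\le Cn$. Since
\[
I_n-nh-\Sigma_n=(H_n-nh)-(F_n-\E F_n),
\]
the estimate \eqref{eq:comparison} follows from Theorem \ref{thm:entropy}.

Suppose that $V(\mu)=\infty$ and that one of the two sequences in the statement converges in distribution. If $b_n/\sqrt n$ were bounded along a subsequence, then by \eqref{eq:comparison} the sequence $(\Sigma_n-a_n)/\sqrt n$ would be tight along it, contrary to Lemma \ref{lem:converse}. So $b_n/\sqrt n\to\infty$, and by \eqref{eq:comparison} the difference of the two sequences tends to zero in $L^2$.
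\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:clt}]
Clearly (b) implies (c), and (c) implies (a) by \eqref{eq:comparison} and Lemma \ref{lem:converse}. Assume (a). Lemma \ref{lem:clt} and Theorem \ref{thm:entropy} give (b) and the convergence of the variance, except that we must still exclude $\sigma=0$.

Let $T_k$ be binomial with parameters $k$ and $1-\beta$. By unimodality, the total variation distance between the laws of $T_k$ and $T_k+1$ is $\max_j\P(T_k=j)=O(k^{-1/2})$. By \eqref{eq:lazy}, the distance between $\mu^{pk}$ and $\mu^{p(k+v)}$ is therefore $O(v/\sqrt k)$. Fix $\epsilon>0$ so small that this distance is at most $\frac12$ for $v\coloneqq\lfloor\epsilon\sqrt k\rfloor$.

Suppose that $\sigma=0$, so that $(I_n-nh)/\sqrt n\to0$ in probability. Let
\[
E_k\coloneqq\{g\in G:-\log\mu^{pk}(g)\le ph(k+v/3)\}.
\]
Since $h>0$, we have $\mu^{pk}(E_k)\to1$. On the other hand $E_k$ has at most $e^{ph(k+v/3)}$ elements, and so
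\[
\mu^{p(k+v)}(E_k)\le\P\bigl(I_{p(k+v)}<ph(k+2v/3)\bigr)+e^{-phv/3}\longrightarrow0.
\]
This contradicts the choice of $\epsilon$.
\end{proof}

\section{Proof of Theorem \ref{thm:deviation}}\label{sec:deviation}

We must describe $X_n$ cheaply to an observer who knows $X_N$. As in the pin-down method of \cite{CFFT}, we specify a nearby position of the walk that lies close to the geodesic from $o$ to $X_No$, and then list the steps in between. Without a moment condition, it may be too expensive to specify that position by its distance from $o$. We specify it instead by the order of magnitude of the $\mu^N$-mass of its shadow. This mass is at least $e^{-I_N}$, so there are typically only $O(N)$ possibilities, however long the steps are.

We use Schottky sets as in \cite{BMSS,gouezel}. Choose loxodromic elements $f_1,\dots,f_{32}$ with disjoint pairs of fixed points. There is $K\ge\delta$ such that $(f_i^k|f_j^l)\le K-\delta$ for all $i\ne j$ and $k,l\in\Z$. Let $R$ and $N_0$ be the acylindricity constants for $\epsilon=2K+6\delta+1$, and put
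\[
L\coloneqq R+K+4\delta.
\]
Each $f_i$ is a product of some number $\ell_i\ge1$ of elements of $\supp\mu$. Let $\ell$ be a common multiple of the $\ell_i$, large enough that every element of
\[
S\coloneqq\{f_i^{\ell/\ell_i}:1\le i\le32\}
\]
satisfies $|s|\ge L+K$. Each $s\in S$ is the product of a word $w_s\in(\supp\mu)^\ell$, which we fix. By \eqref{eq:hyp} and the choice of $K$, every $g\in G$ satisfies
\begin{equation}\label{eq:schottky}
\#\{s\in S:(g|s)>K\}\le1,\qquad\#\{s\in S:(g|s^{-1})>K\}\le1.
\end{equation}

For $(a,s)\in G\times S$ and $i\in\{0,1,2\}$, define the \emph{shadows}
\[
O_i(a,s)\coloneqq\{y\in G:(yo|aso)_{ao}\ge L-i\delta\},
\]
so that $O_0\subseteq O_1\subseteq O_2$. Call the pair $(a,s)$ \emph{outgoing} if $(a^{-1}|s)\le K$, that is, if $(o|aso)_{ao}\le K$.

\begin{lemma}\label{lem:shadows}
The shadows have the following properties.
\begin{enumerate}[(i)]
\item If $(b|s^{-1})\le K$, then $asb\in O_0(a,s)$.
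\item For fixed $a$, the sets $O_2(a,s)$, $s\in S$, are disjoint.
\item Let $(a,s)$ and $(a',s')$ be outgoing with $|a'|\ge|a|+2L$, and let $i\in\{0,1\}$. If $O_i(a,s)$ meets $O_2(a',s')$, then $O_2(a',s'')\subseteq O_{i+1}(a,s)$ for every outgoing pair $(a',s'')$.
\item For $y\in G$ and $t\ge0$, at most $32N_0$ outgoing pairs $(a,s)$ satisfy $y\in O_2(a,s)$ and $t\le|a|\le t+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:identity} we have $(sb|s)=|s|-(b|s^{-1})\ge L$, which is (i). If $O_2(a,s)$ and $O_2(a,s')$ meet, then \eqref{eq:hyp} gives $(s|s')\ge L-3\delta>K$, and so $s=s'$. This is (ii).

Suppose that $(a,s)$ is outgoing and $y\in O_2(a,s)$. Then $K\ge\min\{(o|yo)_{ao},L-2\delta\}-\delta$ by \eqref{eq:hyp}. As $L-2\delta>K+\delta$, we obtain $(o|yo)_{ao}\le K+\delta$. In other words,
\begin{equation}\label{eq:aligned}
(a|y)\ge|a|-K-\delta\qquad\text{and}\qquad d(ao,yo)\le|y|-|a|+2K+2\delta.
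\end{equation}

For (iii), let $y\in O_i(a,s)\cap O_2(a',s')$ and $y'\in O_2(a',s'')$. Applying \eqref{eq:aligned} at $a'$ to both $y$ and $y'$, and then \eqref{eq:hyp}, we get $(y|y')\ge|a'|-K-2\delta$. Hence
\[
(yo|y'o)_{ao}\ge(y|y')-|a|\ge2L-K-2\delta\ge L.
\]
One more use of \eqref{eq:hyp} gives $(y'o|aso)_{ao}\ge L-(i+1)\delta$.

For (iv), fix $s\in S$, and let $x_s$ be the point at distance $R$ from $o$ on a geodesic from $o$ to $so$. Let $x\in\{o,x_s\}$ and $u\coloneqq d(o,x)$. If $(a,s)$ is as in (iv), then $(ax|aso)_{ao}=u\le L-2\delta$, so $(ax|yo)_{ao}\ge u-\delta$ by \eqref{eq:hyp}. Together with \eqref{eq:aligned}, this yields
\[
d(ax,yo)\le d(ao,yo)-u+2\delta\le|y|-t-u+2K+4\delta,\qquad d(o,ax)\le t+1+u.
\]
If $(a',s)$ is a second such pair, then \eqref{eq:four} for the points $ax,a'x,o,yo$ gives $d(ax,a'x)\le2K+6\delta+1$. Thus $a^{-1}a'$ moves both $o$ and $x_s$ by at most $2K+6\delta+1$, which leaves at most $N_0$ possibilities for $a'$.
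\end{proof}

Fix $1\le n\le N$ for the rest of the paper, and let $m\coloneqq\mu^N$. Call a pair $(a,s)$ \emph{light} if it is outgoing and
\[
m(O_2(a,s))\le\frac12\sum_{s'\,:\,(a,s')\text{ outgoing}}m(O_2(a,s')).
\]
At most one term of a nonnegative sum exceeds half of it. So by \eqref{eq:schottky}, for each $a\in G$ there are at most two $s\in S$ for which $(a,s)$ is not light. We say that a pair has \emph{level} $j\in\{0,1,2,\dots\}$ if $2^{-j-1}<m(O_1(a,s))\le2^{-j}$.

\begin{proposition}\label{prop:count}
Let $C_1\coloneqq32N_0(2L+1)$, and let $j\ge0$ be an integer.
\begin{enumerate}[(a)]
\item Each $y\in G$ lies in $O_0(a,s)$ for at most $C_1$ light pairs $(a,s)$ of level $j$.
\item There are at most $C_1(j+1)2^{j+1}$ light pairs of level $j$.
\end{enumerate}
\end{proposition}

\begin{proof}
We claim that for $i\in\{0,1\}$, $y\in G$ and $j\ge0$, at most $C_1$ light pairs satisfy
\[
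y\in O_i(a,s)\qquad\text{and}\qquad2^{-j-1}<m(O_{i+1}(a,s))\le2^{-j}.
\]
Suppose that $(a,s)$ and $(a',s')$ are two such pairs with $|a'|\ge|a|+2L$. Since $(a',s')$ is light, parts (ii) and (iii) of Lemma \ref{lem:shadows} give
\[
m(O_{i+1}(a',s'))\le m(O_2(a',s'))\le\tfrac12\,m(O_{i+1}(a,s))\le2^{-j-1},
\]
a contradiction. So the numbers $|a|$ all lie in an interval of length $2L$, and the claim follows from part (iv).

The case $i=0$ is (a). A pair of level $j$ has $m(O_2(a,s))>2^{-j-1}$. By the case $i=1$, applied to $0,\dots,j$, each $y$ therefore lies in $O_1(a,s)$ for at most $C_1(j+1)$ light pairs of level $j$. Integrating with respect to $m$, we find that the sum of $m(O_1(a,s))$ over all light pairs of level $j$ is at most $C_1(j+1)$. This proves (b).
\end{proof}

Our next task is to find light pairs along the trajectory, on both sides of time $n$. Extend $(g_i)$ to an independent sequence with law $\mu$ indexed by $\Z$, and divide $\Z$ into the \emph{blocks} $(n+j\ell,n+(j+1)\ell]$. Those with $j<0$ are the \emph{left} blocks, and those with $j\ge0$ are the \emph{right} blocks. On each side we order them by their distance from $n$. For some $q\in(0,1)$, the measure $\mu^{\otimes\ell}$ dominates $q$ times the uniform measure on $\{w_s:s\in S\}$. After enlarging the probability space, we may thus \emph{mark} each block with probability $q$, in such a way that the blocks with their marks are independent and identically distributed, and a marked block carries the word $w_s$ for a uniformly distributed $s\in S$.

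A marked block $(k,k+\ell]$ carrying $w_s$ is \emph{good} if it is contained in $(0,N]$ and
\begin{equation}\label{eq:good}
(X_k,s)\text{ is light},\qquad(X_{k+\ell,N}|s^{-1})\le K.
\end{equation}
In that case $X_N\in O_0(X_k,s)$ by Lemma \ref{lem:shadows}(i). If there is a good left block, let $(k_-,k_-+\ell]$ be the first one, and let $J_-$ be the level of its pair $(X_{k_-},s)$. Otherwise put $k_-\coloneqq0$ and $J_-\coloneqq0$. Define $k_+$ and $J_+$ from the first good right block in the same way, with $k_+\coloneqq N$ and $J_+\coloneqq0$ if there is none. A shadow containing $X_N$ has mass at least $e^{-I_N}$. So the levels are well defined, and
\begin{equation}\label{eq:level}
J_\pm\log2\le I_N.
\end{equation}
The costs of listing the steps between these times and $n$ are
\[
A_-\coloneqq\sum_{k_-<i\le n}(\iota_i+1),\qquad A_+\coloneqq\sum_{n<i\le k_+}(\iota_i+1).
\]

\begin{proposition}\label{prop:cost}
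We have $\E A_-\le C$ and $\E\min\{A_-,A_+\}^2\le C$.
\end{proposition}

\begin{proof}
Let $\cF$ be the $\sigma$-algebra generated by the marks and by the contents of all blocks that are unmarked or not contained in $(0,N]$. Given $\cF$, the marked blocks in $(0,N]$ carry independent uniform elements of $S$. Consider any $v$ of these blocks. Revealing the contents of all marked blocks in increasing order of time, we see that these $v$ blocks all fail the first condition in \eqref{eq:good} with conditional probability at most $(2/32)^v$. Revealing them in decreasing order of time and using \eqref{eq:schottky}, we get the same bound for the second condition. If none of $u$ given marked blocks in $(0,N]$ is good, then at least $u/2$ of them fail the same condition. This has conditional probability at most
\[
2\cdot2^u\cdot16^{-u/2}=2^{1-u}.
\]
Let $U_-$ be the least $u\ge1$ such that the $u$th marked left block is good or is not contained in $(0,N]$. Define $U_+$ likewise, and put $U\coloneqq\max\{U_-,U_+\}$. The previous bound gives
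\[
\P(U\ge u\mid\cF)\le8\cdot2^{-u}\quad\text{for all }u\ge1.
\]

Give each unmarked block the weight $\sum_i(\iota_i+1)$, where $i$ runs over the block. Give each marked block the largest value that this sum takes on the words $w_s$. Let $B_u^-$ be the total weight of the left blocks up to and including the $u$th marked one, and define $B_u^+$ likewise. Then $A_\pm\le B_U^\pm$. The variables $B_u^-$ and $B_u^+$ are $\cF$-measurable and independent of each other. Since $H(\mu)<\infty$, Wald's identity gives $\E B_u^\pm\le Cu$. Therefore
\[
\E\min\{A_-,A_+\}^2\le\E[A_-A_+]\le\sum_{u\ge1}\E\bigl[B_u^-B_u^+\,\P(U=u\mid\cF)\bigr]\le C\sum_{u\ge1}u^22^{-u}.
\]
In the same way, $\E A_-\le C\sum_uu2^{-u}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:deviation}]
The measure $\nu\coloneqq\sum_{u\ge0}e^{-u}\mu^u$ has total mass less than $2$, and
\begin{equation}\label{eq:nu}
\nu(X_{k_-}^{-1}X_n)\ge e^{-A_-},\qquad\nu(X_n^{-1}X_{k_+})\ge e^{-A_+}.
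\end{equation}
Let $\pi$ be a probability distribution with full support on the nonnegative integers. For $z\in\supp m$ and $a\in G$, set
\[
\omega_z(a)\coloneqq\mathbf{1}_{a=e}+\mathbf{1}_{a=z}+\sum_s\pi\bigl(\text{level of }(a,s)\bigr),
\]
where the sum is over those $s\in S$ for which $(a,s)$ is light and $z\in O_0(a,s)$. By Proposition \ref{prop:count}(a), we have $\sum_a\omega_z(a)\le C_1+2$. Thus
\[
Q(x|z)\coloneqq\frac1{4(C_1+2)}\sum_{a\in G}\omega_z(a)\bigl(\nu(a^{-1}x)+\nu(x^{-1}a)\bigr)
\]
satisfies $\sum_xQ(x|z)\le1$. Whether or not good blocks exist, $\omega_{X_N}(X_{k_\pm})\ge\pi(J_\pm)$. From \eqref{eq:defect}, \eqref{eq:nu} and Lemma \ref{lem:coding} we deduce that
\begin{equation}\label{eq:main}
D_{n,N}\le\min\bigl\{A_--\log\pi(J_-),\ A_+-\log\pi(J_+)\bigr\}+W+C,
\end{equation}
where $\E W\le0$, $\E\max\{W,0\}^2\le2$, and $C$ does not depend on $\pi$.

To prove \eqref{eq:L2}, take $\pi(j)=1/((j+1)(j+2))$. By \eqref{eq:level} and \eqref{eq:main},
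\[
0\le D_{n,N}\le\min\{A_-,A_+\}+2\log(3+I_N)+\max\{W,0\}+C.
\]
The function $\log^2$ is concave on $[3,\infty)$, so $\|\log(3+I_N)\|_2\le\log(3+NH(\mu))$. Now \eqref{eq:L2} follows from Proposition \ref{prop:cost}.

To prove \eqref{eq:L1}, we first show that $J_-\log2$ is close to $I_n$. Let $Z$ be the pair $(X_{k_-},s)$ of the first good left block, and let $Z\coloneqq*$ if there is no such block. The event $Z=(a,s)$ implies $X_N\in O_1(a,s)$, so it has probability at most $m(O_1(a,s))$. Hence
\[
\cI(Z)\ge J_-\log2,
\]
and this also holds when $Z=*$. In the other direction, give mass $\frac12$ to $*$ and mass $\bigl(4C_1(j+1)^2(j+2)2^j\bigr)^{-1}$ to each light pair of level $j$. The total mass is at most one by Proposition \ref{prop:count}(b). Lemma \ref{lem:coding} then gives $H(Z)\le\E[J_-\log2+3\log(J_-+2)]+C$. Using \eqref{eq:level} and Jensen's inequality, we obtain
\begin{equation}\label{eq:ZJ}
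\E|\cI(Z)-J_-\log2|=H(Z)-\E[J_-\log2]\le C\log2N.
\end{equation}

Next we apply Lemma \ref{lem:coding} to the kernels
\[
Q_1(x|(a,s))=\frac{\nu(a^{-1}x)}2,\quad Q_1(x|*)=\frac{\nu(x)}2,\qquad Q_2((a,s)|x)=\frac{\nu(a^{-1}x)}{128},\quad Q_2(*|x)=\frac12.
\]
By \eqref{eq:nu}, both $H(X_n|Z)$ and $H(Z|X_n)$ are at most $\E A_-+C$, which is bounded by Proposition \ref{prop:cost}. So $\E|\cI(Z)-I_n|\le C$ by \eqref{eq:rokhlin}. Putting $j_0\coloneqq H_n/\log2$ and combining this with \eqref{eq:ZJ}, we get
\[
\rho\coloneqq1+\E|J_--j_0|\le C\bigl(\E|I_n-H_n|+\log2N\bigr).
\]
Finally, take $\pi(j)$ proportional to $e^{-|j-j_0|/\rho}$. The normalizing sum is at most $2/(1-e^{-1/\rho})\le4\rho$, and so $\E[-\log\pi(J_-)]\le1+\log4\rho$. Taking expectations in \eqref{eq:main} gives $\E D_{n,N}\le\E A_-+\log\rho+C$, which proves \eqref{eq:L1}.
\end{proof}

\end{document}
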